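\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm,fullpage}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{condition}[theorem]{Condition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\cO}{\mathcal O}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cF}{\mathcal F}
\newcommand{\cJ}{\mathcal J}
\newcommand{\mX}{\mathrm m_X}

\begin{document}
\title{Zero Entropy Measure Rigidity for Cartan Actions\\ via Multiple Packings of Simplices}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove a rigidity theorem for algebraic Cartan actions of large rank $d$ that reaches far into the zero entropy range. Examples are the unit group of a non-CM number field acting on a torus, and $d$ pairwise coprime multipliers on the circle. If an ergodic measure is not Haar, then at every small scale $r$ nearly all of its mass is covered by $\exp((\log\frac1r)^{\delta_d})$ balls of radius $2r$, where $\delta_d=\exp(-\frac1{20}\sqrt{d/\log d})$. The positive entropy theorems give $r^{-o(1)}$ balls. This follows from a statement about a single scale, which also gives cancellation in exponential sums over certain subgroups of $(\mathbb Z/N\mathbb Z)^*$ of order as small as $\exp((\log N)^\delta)$, for any $\delta>\delta_d$.
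\end{abstract}

{\small\tableofcontents}

\section{Introduction}

\subsection{Background}

Furstenberg \cite{F67} classified the closed subsets of $\mathbb T=\mathbb R/\mathbb Z$ invariant under $\times2$ and $\times3$, and Berend \cite{B83} treated commuting endomorphisms of tori. The corresponding problem for measures is open. It has been solved when the entropy is positive.

\begin{theorem}[Rudolph \cite{R90}, Johnson \cite{J92}]
A probability measure on $\mathbb T$ that is invariant and ergodic under two multiplicatively independent integers greater than $1$, and has positive entropy for one of them, is Lebesgue measure.
\end{theorem}

On tori this is due to Katok and Spatzier \cite{KS96} and to Einsiedler and Lindenstrauss \cite{EL03}. Bourgain, Lindenstrauss, Michel and Venkatesh \cite{BLMV} found a version on the circle that needs entropy at only one scale. Wang extended it to tori. Without its explicit rate, and for invariant measures, his result reads as follows.

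\begin{theorem}[Wang \cite{W}]\label{wang}
Let $G<SL_g(\mathbb Z)$ be abelian of rank at least $2$, contain a totally irreducible element, and lie in no abelian subgroup of larger rank. Let $\mu_k$ be $G$-invariant probability measures on $\mathbb T^g$, and let $r_k\to0$. If all partitions of diameter at most $r_k$ have $\mu_k$-entropy at least $\alpha g\log\frac1{r_k}$, then each limit of the $\mu_k$ dominates $\alpha$ times Haar measure.
\end{theorem}

These results require that $r$-balls have mass at most a power of $r$. The effective error terms let that power tend to zero slowly; see also Burton and Juschenko \cite{BJ}. Einsiedler and Fish \cite{EF} removed the entropy hypothesis for semigroups of polynomial size, which are never finitely generated. For finitely generated actions, recent zero entropy results concern density of orbits (Hochman \cite{H}) and non-concentration near $0$ \cite{NC}, and do not identify the measure.

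\subsection{Statement of main results}

Let $K$ be a number field, $S$ a finite set of places containing the infinite ones, $\cO$ the ring of $S$-integers, and $K_S=\prod_{v\in S}K_v$. Write $\|\cdot\|_v$ for the modulus of $K_v$, so that the product formula holds. Put $\mathfrak a=\{(p_0,\dots,p_d)\in\mathbb R^{d+1}:\sum p_i=0\}$.

\begin{condition}\label{cond}
$\Gamma$ is a subgroup of $\cO^*$ with the following properties.

(1). There are a partition $S=S_0\sqcup\dots\sqcup S_d$, weights $w_v>0$ with sum $1$ on each $S_i$, and a homomorphism $\chi$ from $\Gamma$ onto a lattice in $\mathfrak a$, such that $\log\|u\|_v=w_v\chi_i(u)$ for $v\in S_i$.

(2). No finite index subgroup of $\Gamma$ lies in a proper subfield of $K$.
\end{condition}

Let $X$ be the quotient of $K_S$ by a $\Gamma$-invariant subgroup commensurable with $\cO$, with the quotient metric and Haar probability measure $\mX$. We call the action of $\Gamma$ on $X$ a \emph{Cartan action of rank $d$}. There are two main examples.
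\begin{itemize}
\item $\Gamma$ has finite index in the unit group of a non-CM field, and $X$ is a torus. By \cite[\S2]{W} this covers the groups of Theorem \ref{wang}.
\item $\Gamma$ is generated by pairwise coprime integers $a_1,\dots,a_d>1$. Here $S_0=\{\infty\}$, and $S_i$ consists of the prime factors of $a_i$. The circle is a Lipschitz factor of $X=\mathbb Q_S/\cO$, and measures on $\mathbb T$ invariant under all $\times a_i$ lift to $\Gamma$-invariant measures on $X$.
\end{itemize}

In the following theorems $d_0$ is an absolute constant, and
$$\delta_d=\exp\Big(-\frac1{20}\sqrt{d/\log d}\Big).$$

\begin{theorem}\label{main}
Consider a Cartan action of rank $d\ge d_0$. For every continuous $\varphi\ge0$ on $X$ and every $\epsilon>0$ there is $r_0>0$ such that, for all $r<r_0$ and all $\Gamma$-invariant probability measures $\mu$,
$$\int\varphi\,d\mu\ \ge\ \mu\Big\{x:\mu(B(x,r))\le\exp\big(-(\log\tfrac1r)^{\delta_d}\big)\Big\}\cdot\int\varphi\,d\mX-\epsilon .$$
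\end{theorem}

\begin{theorem}\label{ergodic}
Let $\mu\ne\mX$ be an ergodic invariant probability measure for a Cartan action of rank $d\ge d_0$. For every $\epsilon>0$ and all sufficiently small $r$, a set of measure $1-\epsilon$ is covered by $\exp((\log\frac1r)^{\delta_d})$ balls of radius $2r$. The same holds for non-Lebesgue ergodic measures on $\mathbb T$ under $d$ pairwise coprime multipliers.
\end{theorem}

\begin{theorem}\label{sums}
Fix pairwise coprime $a_1,\dots,a_d>1$ with $d\ge d_0$, and fix $\delta>\delta_d$. Let $H<(\mathbb Z/N\mathbb Z)^*$ contain the $a_i$ and satisfy $|H|\ge\exp((\log N)^\delta)$. Then, uniformly in $H$,
$$\max_{(b,N)=1}\Big|\sum_{h\in H}e^{2\pi ibh/N}\Big|=o(|H|)\qquad(N\to\infty).$$
\end{theorem}

Thus rank $(\log\frac1\delta)^{2+o(1)}$ suffices for the exponent $\delta$, whatever the field or the multipliers. For comparison, the sum-product method \cite{BGK,B09} treats arbitrary subgroups modulo a prime $N$, of order at least $N^{C/\log\log N}$.

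\begin{remark}
We do not prove Furstenberg's conjecture in any rank: measures of smaller complexity, for instance polynomial in $\log\frac1r$, are not excluded. Nothing is proved in small rank, and $r_0$ is ineffective.
\end{remark}

\subsection{Organization of paper and notations}

If Theorem \ref{main} fails, there is a large family of points whose orbits are all biased. We build inside such a family Hilbert cubes $\{x+\sum\varepsilon_l\theta_l:\varepsilon\in\{0,1\}^N\}$ of unbounded dimension. This is contradictory, since averaging over a large cube removes the bias (\S\ref{meas}).

Two orbits stay close on simplices in $\mathfrak a$ (\S\ref{geom}). If two overlapping simplices carry sufficiently independent information, we say that they form a \emph{fork}, and a fork adds a dimension to the cube (\S\ref{cubes}). The core of the paper is \S\ref{growth}, which shows that information grows very slowly in the absence of forks. When one intersects maximal simplices of a given information level, the loss of information must double at each step. So such simplices overlap with small multiplicity, and in high dimension they then cover very little space. Rare large jumps of information are controlled by a Diophantine estimate (\S\ref{dio}). The appendix \S\ref{app} contains the arithmetic consequences.

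Several ideas come from elsewhere. Forks are a finite analogue of the product structure of Einsiedler and Katok \cite{EK}, and they are exploited by the counting argument of K\H{o}v\'ari, S\'os and Tur\'an. Lemma \ref{pack} follows the Elias--Bassalygo argument from coding theory. In \S\ref{dio} we adapt Schmidt's proof of the Subspace Theorem, with the semistability viewpoint of \cite{FW,EvF}. The closest earlier work for \S\ref{dio} and Lemma \ref{nonconc} is the uniform non-concentration theorem on the circle in \cite{NC}. We claim no novelty for that phenomenon, but we need a counting form of it over number fields, which we prove.

\begin{notation}
We put $D=d+1$. The words ``$d$ large'' refer to an absolute constant, and we assume this throughout. Implied constants may depend on the action and on parameters declared fixed. For $c,c'\in\mathbb R^D$, the symbols $\le,\wedge,\vee$ are understood coordinatewise, and $|c|=\sum c_i$ is the signed sum. For real $t$, $c+t$ means that $t$ is added to every coordinate. Distances in $\mathbb R^D$ are taken in the maximum norm. Finally,
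\begin{equation}\label{kdef}
k=\big\lfloor\sqrt{d/(40\log d)}\big\rfloor,\qquad t_1=2^{\lfloor k/2\rfloor},\qquad t_0=1/t_1 .
\end{equation}
Then $\delta_d\ge200t_0$, and $t_1$ exceeds any fixed power of $d$.
\end{notation}

\section{Windows and simplices}\label{geom}

\subsection{Preliminaries on the action}

We may take $\Gamma$ torsion free. We may also take $X=K_S/\cO$, because $X$ is finitely covered by a copy of this space, and the uniform lift of a measure gives small balls no more mass. For $p\in\mathfrak a$ choose $u_p\in\Gamma$ with $\chi(u_p)=p+O(1)$, using a fixed fundamental parallelepiped.

A \emph{window} is a vector $c\in\mathbb R^D$, and $|c|$ is its \emph{size}. It defines a simplex and a box,
$$T(c)=\{p\in\mathfrak a:p\le c\},\qquad B(c)=\{z\in K_S:\|z\|_v\le e^{-w_vc_i}\text{ for all }i\text{ and }v\in S_i\}.$$
Let $U(c)$ be the image of $B(c)$ in $X$. Then $uU(c)=U(c-\chi(u))$. Fix $\iota>0$ such that a sum of four elements of $B(c)$ always lies in $B(c-\iota)$.

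For $\tilde z\in K_S$ let $c(\tilde z)\in(-\infty,\infty]^D$ be the largest $c$ with $\tilde z\in B(c)$. The \emph{simplices of} $z\in X$ are the sets $T(c(\tilde z))$, indexed by the lifts $\tilde z$ of $z$. By the product formula, distinct lifts satisfy
\begin{equation}\label{disj}
|c(\tilde z)\wedge c(\tilde z')|\le D\iota .
\end{equation}
Consequently
\begin{equation}\label{hull}
U(c)\cap U(c')=U(c\vee c')\qquad\text{if }|c\wedge c'|>D\iota .
\end{equation}

A \emph{$c$-cell} is a translate of $U(c+\iota)$. Two points in one $c$-cell differ by an element of $U(c)$. The set $U(c-\iota)$ is covered by $O(1)$ $c$-cells, and $X$ by $O(e^{|c|})$ of them when $|c|\ge0$. For a probability measure $\alpha$, a maximal disjoint family of translates shows that
\begin{equation}\label{cover}
\{x:\alpha(x+U(c))\ge e^{-s}\}\text{ is covered by }O(e^s)\ c\text{-cells}.
\end{equation}

A \emph{cube} in $\mathfrak a$ is an axis-parallel cube in the coordinates $p_1,\dots,p_d$. A cube of side $n$ lies in a simplex of size $dn$. Let $\cQ_j$ be the partition into dyadic cubes of side $2^j$, and $Q_j(p)$ the cube containing $p$. For $Q\in\cQ_j$, let $p_Q$ be its lower corner, $\hat Q\in\cQ_{j+1}$ its parent, and
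$$c(Q)=p_Q+D2^j .$$
Then $Q\subset T(c(Q))$, and $c(Q)\le c(\hat Q)\le p+4D2^j$ for all $p\in Q$.

\begin{definition}
A point $z\in X$ is \textbf{$\kappa$-free} on a cube of side $n$ if no simplex of $z$ of size at least $\kappa n$ meets the cube.
\end{definition}

\subsection{Multiple packings}

\begin{lemma}\label{pack}
Let $\mathcal T$ be a family of windows of size $L$, and $V$ a cube of side at least $D^2L$. Suppose that the simplices $T(c+L/D^2)$, $c\in\mathcal T$, cover more than a proportion $2^{-6k}$ of $V$. Then there are $c^1,\dots,c^k\in\mathcal T$ such that the windows $w^l=c^1\wedge\dots\wedge c^l$ satisfy
$$|w^k|\ge\frac L{16k},\qquad|w^l\vee c^{l+1}|\ge L+\frac L{D^3}\quad(1\le l<k).$$
\end{lemma}

\begin{proof}
Discard the simplices missing $V$, and take a maximal subfamily whose windows are at mutual distance more than $L/D^2$. Its simplices $T(c+2L/D^2)$ cover the original union, and each has at most $e^2$ times the volume of $T(c)$. So the $T(c)$ in the subfamily have total volume at least $e^{-2}2^{-6k}\operatorname{vol}V$.

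Put $c^+=c+L/(16kD)$. Call $p\in T(c^+)$ \emph{deep} if at most $D/(2k)$ coordinates of $c^+-p$ are less than $L/(4kD)$. For uniformly random $p$, a given coordinate is so small with probability at most $1/(4k)$. Hence at least half of $T(c^+)$ is deep. All the $T(c^+)$ lie in a cube of volume at most $2\operatorname{vol}V$, and $(1+\frac1{16k})^d\ge e^{d/(17k)}\ge D^{2k}$. So some point $p$ is deep for at least $D^k$ members.

For any $k$ of these members, the meet of the vectors $c^+-p\ge0$ has at least $D/2$ coordinates that are at least $L/(4kD)$. Hence the meet of the corresponding $c$ has size at least $L/(8k)-L/(16k)$.

Let $c^k$ be any of the $D^k$ members. Every other one has the same size, so it exceeds $c^k$ by more than $L/D^3$ in some coordinate. At least $D^{k-1}$ do so in the same coordinate. Choose $c^{k-1}$ among those, and continue. Then $w^l$ exceeds $c^{l+1}$ by more than $L/D^3$ in some coordinate.
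\end{proof}

We also use Kneser's inequality. If $T$ is a convex body with $0$ in its interior, $Z$ is bounded and $0<\lambda<1$, then
\begin{equation}\label{kneser}
\operatorname{vol}(Z+\lambda T)\ge\lambda^d\operatorname{vol}(Z+T).
\end{equation}
Indeed, for finite $Z$ the Voronoi cells for the gauge of $T$ are star-shaped about their centres, and one contracts each cell. The general case follows by approximation.

\section{Sparsity of large simplices}\label{dio}

For an integer $A\ge D$, let $E(A)$ be the set of $j\ge0$ such that some $z\in X$ has $4A$ simplices of size at least $2^j$, all meeting one simplex of size $A2^j$.

\begin{proposition}\label{count}
$\#E(A)=O(A^{11})$.
\end{proposition}

The problem has dimension about $4A$, and the bounds in \cite{EvF} are exponential in the dimension. We avoid this loss by using a determinantal hypersurface in place of an exterior power. In this section, implied constants do not depend on $A$ or $j$. Heights $h$ are logarithmic, and $v_0$ is a fixed infinite place. We quote two results.

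\emph{Minkowski's second theorem over $K$} \cite{BV}. For $v\in S$ give $K^N$ the norm $\max_i\|y_{vi}(x)\|_ve^{-t_{vi}}$, where the linear forms $y_{v1},\dots,y_{vN}$ form a matrix in $GL_N(\mathbb Z)$. Use the maximum norm at the other places, and let $H$ be the product of all the norms. Then $K^N$ has a basis with $\sum_i\log H(x^i)\le-\sum_{v,i}t_{vi}+O(N^2)$.

\emph{Evertse's form of Roth's lemma} \cite[Theorem 3]{Ev}. Let $m\ge2$, and let $F\ne0$ have algebraic coefficients and be homogeneous of degree $r_h$ in the $h$-th of $m$ pairs of variables. Let $\xi_h\in\mathbb P^1(\overline{\mathbb Q})$. Suppose that $r_h/r_{h+1}\ge2m^3$ and that, with absolute heights, $r_hh(\xi_h)>(3m^3)^m(h(F)+\sum r_l)$ for all $h$. Then $F$ has index less than $1$ at $(\xi_1,\dots,\xi_m)$, a derivative in the $h$-th pair having weight $1/r_h$.

\subsection{A subspace of large height}

\begin{lemma}\label{basis}
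Let $j\in E(A)$ and $L=2^j$, with $L/A^3$ sufficiently large. Then there are integers $1\le q<N<4A$, a basis $x^1,\dots,x^N\in\cO^N$ of $K^N$, forms $y_{vi}$ and real numbers $\tau_{vi}=O(AL)$ $(v\in S,\ i\le N)$ such that:

(i). each matrix $(y_{vi})_i$ and its inverse have entries $0,\pm1$, and $\sum_{v,i}\tau_{vi}\le O(A^2)$;

(ii). $\log\|y_{vi}(x^l)\|_v\le\tau_{vi}+O(A)$, and this improves by $L/(16A)$ when $v=v_0$ and $l\le q<i$;

(iii). the span $W$ of $x^1,\dots,x^q$ has $h(W)\gg L$.
\end{lemma}

\begin{proof}
Let $z_l$ be the $4A$ lifts. Choose windows $c^l\le c(z_l)$ of size $L$ whose simplices still meet the given simplex. For a set $I$ of indices put $\omega(I)=|\bigvee_{l\in I}c^l|$. Then $\omega(I)\le AL+DL\le2AL$.

Take a partition of the indices that minimizes the sum of $\omega(I)-L/2$ over its parts. Singletons give $2AL$, and the trivial partition gives less. So some part has $n\ge2$ elements. Call it $\{1,\dots,n\}$, and let $\omega$ be its value. By minimality, each partition $P_0,\dots,P_s$ of this part satisfies
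\begin{equation}\label{stable}
\textstyle\sum_b\omega(P_b)\ge\omega+sL/2 .
\end{equation}

Put $t_{vl}=w_vc^l_i$ for $v\in S_i$. Then $\sum_vt_{vl}=L$ and $|t_{vl}-t_{vl'}|\le2AL$. Multiplying $z$ by an element of $\Gamma$, we arrange that $t_{vl}=O(AL)$. On the space $\{x\in K^n:\sum x_l=0\}$, of dimension $N=n-1$, use the norms $|x|_v=\max_l\|x_l\|_ve^{-t_{vl}}$ for $v\in S$. Omitting a coordinate with largest $t_{vl}$ changes $|x|_v$ by a factor at most $n^2$. The remaining coordinates are our forms $y_{vi}$. Their weights have total $\Delta_0=nL-\omega$, and $\Delta_0\ge NL/2$ by \eqref{stable}.

By Minkowski's theorem there is a basis for which the numbers $\lambda_i=-\log H(x^i)$ decrease and have sum at least $\Delta_0-O(n^2)$. The product formula for one nonzero coordinate gives $\lambda_1\le L$. Hence $\lambda_i=O(AL)$, and also $\lambda_1\ge L/3$. The form $\sum x_lz_l=\sum x_l(z_l-z_1)$ is nonzero and has coefficients in $\cO$. At $v\in S$ it is at most $n^2|x|_v$. The product formula for a nonzero value of it gives $\lambda_N\le O(\log n)$. So there is $q<N$ with
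$$\lambda_q-\lambda_{q+1}\ge L/(4n),\qquad\lambda_{q+1}<L/3 .$$

Put $s=N-q$. Let $p_J$ be the Pl\"ucker coordinates of $W\subset K^n$, scaled so that one equals $1$, and write $t_v(J)=\sum_{l\in J}t_{vl}$. A nonzero $p_J$ has $\log\|p_J\|_v\ge-O(h(W))$. Estimating $x^1\wedge\dots\wedge x^q$ at every place gives
\begin{equation}\label{wedge}
\sum_{v\in S}\min_{p_J\ne0}t_v(J)+O(h(W))\ \ge\ \sum_{i\le q}\lambda_i-O(n^2)\ \ge\ \Delta_0-\frac{sL}3-O(n^2).
\end{equation}
Now $p_J\ne0$ exactly when the standard vectors indexed by the complement of $J$ form a basis of $K^n/W$. This space has dimension $s+1$, and no standard vector vanishes in it. Take a complete flag spanned by standard vectors. Let $P_0,\dots,P_s$ record the step at which each standard vector enters the flag. Every transversal of this partition is a basis. So the sum on the left of \eqref{wedge} is at most $nL-\sum\omega(P_b)\le\Delta_0-sL/2$. Thus $h(W)\gg L$. Identifying our space with $K^N$ by dropping a coordinate changes $h(W)$ by $O(n^2)$, which proves (iii).

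The rest is Davenport's lemma. By compactness of the norm one id\`ele class group, scale the $x^l$ to be $S$-integral, with $|x^l|_{v_0}\ll e^{-\lambda_l}$ and $|x^l|_v\ll1$ for the other $v\in S$. Perform Gaussian elimination over $K_{v_0}$, always pivoting on the largest weighted coordinate. After reordering the $y_{v_0i}$, this gives vectors $x^l_*$ in $x^l+\operatorname{span}(x^1,\dots,x^{l-1})$ with $y_{v_0i}(x^l_*)=0$ for $i<l$ and $|x^l_*|_{v_0}\le e^{-\lambda_l+O(n)}$.

Since $\cO$ is cocompact in $K_S$, each element of $K_{v_0}$ is within $O(1)$ of an element of $\cO$ that is bounded at the other places. Subtracting such multiples of $x^{l-1},\dots,x^1$ in turn, replace $x^l$ by a vector of the form $x^l_*+\sum_{i<l}O(1)x^i_*$ at $v_0$. Its $i$-th weighted coordinate there is at most $\exp(-\lambda_{\min(i,l)}+O(n))$. At the other places of $S$ its norm is $O(n^2)$. Let $\tau_{vi}$ be the weight of $y_{vi}$, diminished by $\lambda_i$ if $v=v_0$. Then (i) and (ii) hold.
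\end{proof}

\subsection{The auxiliary polynomial}

\begin{proof}[Proof of Proposition \ref{count}]
Let $m=C_1A^{10}$, with $C_1$ a large integer. If the proposition fails with a sufficiently large constant, we find $j_1<\dots<j_m$ in $E(A)$ such that the $L_h=2^{j_h}$ satisfy $L_{h+1}\ge2m^3L_h$, and $j_1/A^{11}$ is as large as we wish. Apply Lemma \ref{basis} to each. Let $r$ be a large multiple of $L_m$ and put $r_h=r/L_h$. When discussing a single block we omit $h$ from $N,q,s=N-q,L$ and $W$.

\emph{Construction.} Let $\mathcal V_h$ be the space of forms of degree $r_h$ in the entries of an $N\times s$ matrix $Z$. For $v\in S$, let $Y_v$ be the matrix obtained by applying the forms $y_{vi}$ to the columns of $Z$. The monomials in $Y_v$ are a basis of $\mathcal V_h$. We give the entries of row $i$ the weight $\tau_{vi}$.

At $v_0$ we modify this basis. Let $\Delta$ be the minor of the last $s$ rows of $Y_{v_0}$, and $\Pi$ its diagonal term. In each monomial replace the largest power $\Pi^e$ dividing it by $\Delta^e$, and lower the weight by $eL/(16A)$. This is again a basis. To see this, give entry $(i,i')$ of the minor the auxiliary degree $ii'$, so that $\Pi$ is the unique top term of $\Delta$. Rewriting $\Pi$ as $\Delta-(\Delta-\Pi)$ then ends after at most $N^2r_h$ rounds. In particular, the monomials in $Z$ have integer coordinates at most $\exp O(A^4r_h)$ in all our bases.

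For a uniformly random monomial, $\mathbb P(e\ge u)=\prod_{i=1}^{Ns-1}(1-\frac{us}{r_h+i})\ge\frac12$ when $u\le r_h/(2N^3)$. So the mean of $e$ is at least $r_h/(5N^3)$. By (i), the mean weights in one block, summed over $v\in S$, are at most $-r/(10^4A^4)$. Each weight is $O(Ar)$.

Use the product bases of $\bigotimes\mathcal V_h$, and put $\epsilon=(2\cdot10^4A^4\#S)^{-1}$. Call a basis element at $v$ \emph{heavy} if its weight exceeds the mean by more than $\epsilon mr$. By Chebyshev's inequality, at most a proportion $1/(2\#S)$ are heavy once $C_1$ is large. Siegel's lemma gives a nonzero $P\in\bigotimes\mathcal V_h$, with integer coefficients at most $\exp O(A^4r_1)$, whose expansions contain no heavy element.

\emph{Non-vanishing.} Let $\pi:K^N\to K^s$ have kernel $W$, and put $f_h(Z)=\det(\pi Z)$. We claim that $P$ is not in the ideal generated by the products $\prod f_h^{i_h}$ with $\sum i_h/r_h\ge1$.

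Normalize $\pi$ to contain an identity block. By (iii), some entry of $\pi$ has height $\gg L/A^2$. Hence two nonzero maximal minors $p,p'$ of $\pi$ that share $s-1$ columns satisfy $h(p:p')\gg L/A^2$. For each shared index, select the entry of $Z$ in that row and in one of the first $s-1$ columns, using each column once. Select also the two entries $\zeta,\zeta'$ of the last column in the two remaining rows. Grade polynomials by their degree in the selected entries. The top part of $f_h$ is then a monomial times $\ell_h=p\zeta\pm p'\zeta'$.

Choose a basis of $\mathcal V_h$ adapted both to this degree filtration and to the filtration by powers of $f_h$. The top parts of its elements are linearly independent. So if the claim were false, the top part of $P$ would lie in the ideal generated by the $\prod\ell_h^{i_h}$ with $\sum i_h/r_h\ge1$. Extract a nonzero coefficient with respect to all variables other than the pairs $\zeta,\zeta'$, and multiply it by a monomial to restore the degrees $r_h$. The result has height $O(A^4r/L_1)$, and has index at least $1$ at the zeros $\xi_h$ of the $\ell_h$. But $r_hh(\xi_h)\gg r/A^2$ and $(3m^3)^m=\exp O(A^{11})$. This contradicts Evertse's lemma.

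\emph{Evaluation.} In each block substitute $Z=(x^1,\dots,x^N)M$. Then $f_h$ becomes a constant multiple of $\det M^-$, where $M^-$ consists of the last $s$ rows of $M$. Expand $P$ in powers of these determinants, with coefficients in fixed complements to their multiples. Let $(i_h)$ be a multi-index that occurs and has least $\sum i_h/r_h$. This sum is less than $1$.

Apply $\prod\partial_h^{i_h}/i_h!$, where $\partial_h$ differentiates in the last entry of $M_h^-$. The determinants are absolutely irreducible, so the result does not vanish identically where they all vanish. Substitute $M^-=M'M''$, with $M'$ of format $s\times(s-1)$ and $M''$ of format $(s-1)\times s$. We obtain a nonzero polynomial $G$ with coefficients in $\cO$.

By (ii), a basis element at $v\ne v_0$ contributes at most $\exp(\text{weight}+O(A^4r_1))$ to the coefficients of $G$. At $v_0$, the Cauchy--Binet formula writes $\Delta$ as a multiple of $\det M^-$ plus a polynomial whose coefficients gain the factor $e^{-L/(16A)}$. In the expansion of $\Delta^e$, only terms with at most $i_h$ factors $\det M^-$ survive. So the same bound holds at $v_0$, with an extra factor at most $\exp(\sum i_hL_h)\le e^r$. The product formula for a nonzero coefficient of $G$ gives
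$$0\le-\frac{mr}{2\cdot10^4A^4}+r+O(A^4r/L_1),$$
which is false.
\end{proof}

\subsection{Counting simplices in a cube}

\begin{corollary}\label{sparse}
There are numbers $\rho_i>0$ $(i\ge i_0)$ with $\sum\rho_i^{1/2}<\infty$ such that the following hold for all $z\in X$.

(i). For $l\ge i\ge i_0$, a cube of side $2^l$ meets at most $4D(2^{l-i}+\rho_i2^{d(l-i)})$ simplices of $z$ of size at least $2^i$. In particular, for fixed $C$, the $C2^i$-neighbourhoods of those of size less than $2^{i+1}$ cover a proportion $O(\rho_i+2^{i-l})$ of the cube.

(ii). Let $j\ge i_0$, $m\ge1$ and $V\in\cQ_{j+m}$. The proportion of cubes $Q\in\cQ_j$ in $V$ with $z\in U(c(Q))\setminus U(c(\hat Q))$ is at most $5^d\big(2^{-m}+\sum_{i\ge j}2^{j-i}\rho_i\big)$.
\end{corollary}

\begin{proof}
For large $i$, let $a_i\le i$ be the largest power of two such that $i\notin E(Da)$ for all powers of two $a\le a_i$. By Proposition \ref{count}, $\#\{i:a_i<a\}=O(a^{11})$. So $\rho_i=a_i^{-24}$ has the required summability. A cube of side $a2^i$, with $a\le a_i$ a power of two, meets fewer than $4Da$ of the simplices. Subdividing larger cubes gives (i).

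In (ii), the point $p_Q$ lies in a simplex of $z$ of size at least $2^j$, and in some coordinate it is within $4D2^j$ of the facet. A simplex with size in $[2^i,2^{i+1})$ accounts for at most $5D^24^d2^{(i-j)(d-1)}$ such grid points. The bound for $i=j+m$ also applies, within $V$, to all larger simplices. Multiply by the bound in (i) and sum over $j\le i\le j+m$.
\end{proof}

\section{Growth of information}\label{growth}

In this section $Q_0\in\cQ_J$ has side $n=2^J$, and $o(1)$ refers to $J\to\infty$. Let $\cF\subset X$ have at most $e^{2n}$ elements, and let $\alpha$ be the uniform probability measure on it. The \emph{information} of $x\in\cF$ in the window $c$ is
$$f_x(c)=-\log\alpha(x+U(c)).$$
It is nonnegative and increases with $c$. We write $f_x(Q)=f_x(c(Q))$.

\subsection{Typical points and forks}

\begin{lemma}\label{typ}
All $x\in\cF$ outside a set of measure $o(1)$ satisfy
$$f_x(Q)\le|c(Q)|+J^2,\qquad-\log\alpha\Big(\bigcap_{Q\in\mathcal S}\big(x+U(c(Q))\big)\Big)\le\sum_{Q\in\mathcal S}\big(f_x(Q)+J^2\big)$$
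for all dyadic cubes $Q\subset Q_0$ of side at least $1$ and all families $\mathcal S$ of such cubes.
\end{lemma}

\begin{proof}
There are at most $2n^d$ cubes. For one cube, the first inequality fails on a set of measure $O(e^{-J^2})$, since $O(e^{|c|})$ cells cover $X$. For the second, fix $\mathcal S$ with $q$ members and fix the integers $s_Q=\lceil f_x(Q)\rceil$. By \eqref{cover}, the points concerned are covered by $\prod O(e^{s_Q})$ intersections of cells. So those violating the inequality have measure at most $O(e^{-J^2})^q$. There are $O(n^{d+1})^q$ choices of the data, and the sum over $q\ge1$ is $o(1)$.
\end{proof}

We call these points \emph{typical}. Fix a level $\lambda_0\ge2\log J$, and put
$$\tau=2^{2-k}e^{\lambda_0},\qquad h_j=2^{j-1}/D^4,\qquad m_1=D^2+8\log_2t_1 .$$

\begin{definition}
A \textbf{fork} for $x$ at scale $j$ is a pair of windows $a,b\in\mathbb Z^D$ with $|a\wedge b|\ge2^j$ and
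$$f_x(a\vee b-h_j)>\max\big\{f_x(b),\ 2f_x(a)-f_x(a\wedge b-h_j)\big\}+\tau .$$
It is \textbf{near} $V\in\cQ_{j+m_1}$ if $a$ and $b$ are within distance $2D2^{j+m_1}$ of $p_V$. The cube $V$ is \textbf{calm} if there is no such fork near it.
\end{definition}

Suppose that $V$ is calm and $j$ is large. By rounding down, real windows $a,b$ within distance $D2^{j+m_1}$ of $p_V$ with $|a\wedge b|\ge2^{j+1}$ satisfy
\begin{equation}\label{nofork}
f_x(a\vee b-2h_j)\le\max\big\{f_x(b),\ 2f_x(a)-f_x(a\wedge b-2h_j)\big\}+\tau .
\end{equation}

\subsection{Crossing a single level}

Fix a typical $x$ and write $f=f_x$. For $s\ge e^{\lambda_0}$, call $Q$ \emph{$(s,t)$-steep} if $f(Q)\le s$ and $f(\hat Q)>e^{t/2}s$. The next lemma is the source of the exponent $\delta_d$.

\begin{lemma}\label{small}
If $j$ is large and $V\in\cQ_{j+m_1}$ is calm, then at most a proportion $2^{-4k}$ of the cubes $Q\in\cQ_j$ in $V$ are $(s,t_0)$-steep.
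\end{lemma}

\begin{proof}
Measure lengths in units of $2^j$, and write $h=2h_j=D^{-4}$. For $0\le i\le M=D^4$ put
$$L_i=D^2\big(1+\tfrac1{2D^3}\big)^i,\qquad s_i=(1+2^{3-k})^is .$$
Then $D^2e^{D/3}\le L_M\le D^2e^{D/2}$ and $s_M\le e^{t_0/2}s$. Let $\Omega_i$ be the set of $p\in V$ that have a \emph{witness}, that is, a window $c$ with $|c|=L_i$, $f(c)\le s_i$ and $p\le c+ih$. Every steep cube lies in $\Omega_0$.

We claim that $\operatorname{vol}(\Omega_i\setminus\Omega_{i+1})\le2^{-6k}\operatorname{vol}V$. Suppose not. Since $ih\le1\le L_i/D^2$, Lemma \ref{pack} applies to the witnesses of the points of this set. It gives $c^1,\dots,c^k$. Put
$$a^1=c^1,\qquad a^{l+1}=a^l\wedge c^{l+1}-h,\qquad g^l=a^l\vee c^{l+1}-h .$$
Since $a^l\ge w^l-kh$, we have $|a^l\wedge c^{l+1}|\ge2$ and $|g^l|\ge L_{i+1}$. Also $g^l\ge c^{l+1}-h$. If $f(g^l)\le s_{i+1}$, a window of size $L_{i+1}$ between $c^{l+1}-h$ and $g^l$ would put the point witnessed by $c^{l+1}$ into $\Omega_{i+1}$. Hence $f(g^l)>s_{i+1}=s_i+2\sigma$, where $\sigma=2^{2-k}s_i\ge\tau$. Now \eqref{nofork} gives $2f(a^l)-f(a^{l+1})>s_i+\sigma$, that is,
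$$s_i+\sigma-f(a^{l+1})>2\big(s_i+\sigma-f(a^l)\big)\qquad(1\le l<k).$$
The bracket is at least $\sigma$ for $l=1$. So $s_i+\sigma>2^{k-1}\sigma=2s_i$, which is absurd. The claim follows.

Consider the windows $c$ with $|c|=L_M$ and $f(c)\le s_M$ for which $T(c+1)$ meets $V$. The union of the $T(c+1)$ contains $\Omega_M$ and has volume at most $2\operatorname{vol}V$. The union of the $T(c-4D)$ meets no steep cube, because $p\le c-4D$ and $p\in Q$ imply $c(\hat Q)\le c$. By \eqref{kneser}, the two unions differ in volume by at most $10de^{-D/3}\operatorname{vol}V$. So the proportion of steep cubes is at most $D^42^{-6k}+10de^{-D/3}\le2^{-4k}$.
\end{proof}

Large jumps are rare whether or not there are forks. Put
$$\sigma_j=2^{j-J}+\sum_{i\ge j}2^{j-i}\rho_i .$$

\begin{lemma}\label{large}
Let $j\ge i_0$ and $m\ge1$, let $V\in\cQ_{j+m}$ lie in $Q_0$, and suppose $e^{t/2}>3\cdot2^{md}$. Then at most a proportion $5^d(2^{-m}+\sigma_j)$ of the cubes $Q\in\cQ_j$ in $V$ are $(s,t)$-steep.
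\end{lemma}

\begin{proof}
Suppose that the family $\mathcal S$ of steep cubes is larger, and let $q\le2^{md}$ be its cardinality. By Corollary \ref{sparse}(ii), a point lying in $x+U(c(Q))$ for all $Q\in\mathcal S$ lies in $x+U(c(\hat Q))$ for some $Q\in\mathcal S$. Lemma \ref{typ} gives $e^{-q(s+J^2)}\le q\exp(-e^{t/2}s)$. Since $s\ge J^2$, this implies $e^{t/2}\le3q$, a contradiction.
\end{proof}

\subsection{Summation over scales}

\begin{proposition}\label{slow}
Fix $\gamma>0$ and a sufficiently small $\kappa>0$. Let $\cJ=\{j_0,\dots,j_1-1\}$ have length $J'$, where $j_0,J'\ge\gamma J/2$ and $j_1\le J+\log_2\kappa+1$. Put $\Lambda=10t_0J'$, and let $x$ be typical. For all $p$ outside a proportion $O(\kappa^{1/2})+o(1)$ of $Q_0$, the inequalities
$$f_x(Q_{j_0}(p))\le e^{\lambda_0},\qquad f_x(Q_{j_1}(p))\ge e^{\lambda_0+\Lambda}$$
imply that $Q_{j+m_1}(p)$ is not calm for at least $t_0^2J'$ values of $j\in\cJ$.
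\end{proposition}

\begin{proof}
Let $\psi_j(p)$ be $\log f_x(Q_j(p))$, truncated to $[\lambda_0,\lambda_0+\Lambda]$. At the points concerned, the jumps $\Delta_j=\psi_{j+1}-\psi_j\ge0$ have sum $\Lambda$ over $\cJ$. Note that $\sigma:=\sum_{j\in\cJ}\sigma_j^{1/2}=O(\kappa^{1/2})+o(1)$.

Jumps of size at most $t_0$ contribute at most $\Lambda/10$. Any other jump lies in $(t,2t]$ for a power of two $t\ge t_0$. Put $\vartheta=\max(t,t_1)$ and $m(t)=D^2+8\log_2\vartheta$. Call $(j,t)$ \emph{moderate} if $2^{m(t)}\sigma_j\le1$. This implies $j+m(t)\le J$, and it holds for all $t\le t_1$, where $m(t)=m_1$. For $t>t_1$, Lemma \ref{large} is available for all $m\le m(t)$ with $j+m\le J$.

\emph{Jumps that are not moderate.} Those with $t\le\sigma_j^{1/2}\Lambda$ contribute at most $2\sigma\Lambda\le\Lambda/10$. For given $j$, let $t'$ be the least non-moderate value exceeding $\sigma_j^{1/2}\Lambda$. If $\Delta_j>t'$, then $Q_j(p)$ is $(e^\lambda,t')$-steep for one of $O(\sigma_j^{-1/2})$ levels $\lambda$ spaced $t'/2$ apart. By Lemma \ref{large} with $\sigma_j\le2^{-m}<2\sigma_j$, this happens on a proportion $O(\sigma_j^{1/2})$ of $Q_0$. We discard all these $p$, a proportion $O(\sigma)$.

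\emph{Moderate jumps with $\psi_{j+m(t)}-\psi_j>t\vartheta^2$.} For given $p$ and $t$, these differences have sum at most $m(t)\Lambda$ over $j$. So such jumps contribute at most $\sum_t2m(t)\vartheta^{-2}\Lambda\le\Lambda/10$.

\emph{Jumps with $t\le t_1$ for which $Q_{j+m_1}(p)$ is not calm.} Each contributes at most $2t_1$.

\emph{The remaining jumps.} Let $Z_j(t)$ be the set of $p$ having such a jump. It is a union of cubes of $\cQ_j$. Within one cube of $\cQ_{j+m(t)}$, each of them is $(e^\lambda,t)$-steep for one of at most $2\vartheta^2+1$ levels $\lambda\in\psi_{j+m(t)}-\frac t2\mathbb Z$. By Lemma \ref{small} if $t\le t_1$, and by Lemma \ref{large} otherwise, each level accounts for a proportion at most $\vartheta^{-8}$. Thus the conditional expectation of $\mathbf 1_{Z_j(t)}$ on $\cQ_{j+m(t)}$ is at most $3\vartheta^{-6}$.

After subtracting these conditional expectations, the functions for scales at least $m(t)$ apart are orthogonal. So $\sum_{j,t}2t\mathbf 1_{Z_j(t)}$ is at most $J'\sum_t6t\vartheta^{-6}\le\Lambda/10$, plus a function whose $L^2$ norm for normalized volume is
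$$\ll\sum_tt\big(m(t)\vartheta^{-6}J'\big)^{1/2}\ll\sqrt{J'}.$$
Outside a proportion $o(1)$ of $Q_0$, the remaining jumps therefore contribute at most $\Lambda/5$.

Hence the scales that are not calm contribute at least $\Lambda/2$. Their number is at least $\Lambda/(4t_1)\ge t_0^2J'$.
\end{proof}

\section{From forks to Hilbert cubes}\label{cubes}

\subsection{A common difference}

We keep the notation of \S\ref{growth}.

\begin{lemma}\label{fork}
Fix $0<\kappa'<1$ and $q\in\mathbb N$. There are $r\in\mathbb N$ and $C_d$, the latter depending only on $d$, such that the following holds for large $J$. Let $2^j$ and $\tau$ exceed a fixed positive power of $n$, with $j\le J$. Let $(a,b)$ be a fork at scale $j$ near $V$ for all $x$ in a set $\cF_1\subset\cF$ with $\alpha(\cF_1)\ge n^{-O(1)}$. Then there are a cube $Q'\in\cQ_{j-r}$ within distance $C_d2^j$ of $V$, a point $\theta\in X$, and $\cF'\subset\cF_1$ with $\log\#\cF'\gg\tau$, such that:

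(i). $\theta,2\theta,\dots,q\theta$ and all differences of distinct points of $\cF'$ are $\kappa'$-free on $Q'$;

(ii). each $y\in\cF'$ has a partner $y'\in\cF_1$ with $u_p(y+\theta-y')=o(1)$, uniformly in $y$ and $p\in Q'$.
\end{lemma}

\begin{proof}
Write $h=h_j$ and $\ell=2^{j-r}$. We take an integer $A$ large in terms of $d,\kappa',q$, and then $r$ large in terms of $d$ and $A$.

\emph{Step 1: the difference $\theta$.} Shrinking $\cF_1$ by a factor $n^{O(1)}$, assume that $f_x(a\wedge b-h)$, $f_x(a)$ and $f_x(b)$ have constant integer parts $F_0,F_1,F_2$. Put $F_3=\max(F_2,2F_1-F_0)+\tau-1$. Then
\begin{equation}\label{light}
\alpha(x+U(a\vee b-h))\le e^{-F_3}\qquad(x\in\cF_1).
\end{equation}
By \eqref{cover}, some $(a\wedge b-h)$-cell meets $\cF_1$ in a set $Y$ with $\alpha(Y)\ge n^{-O(1)}e^{-F_0}$. For $x,x_0\in Y$ we have $x+U(a)\subset x_0+U(a\wedge b-h)$. So the argument for \eqref{cover} partitions $Y$ into $O(e^{F_1-F_0})$ pieces contained in $a$-cells. In the same way it partitions $Y$ into $O(e^{F_2-F_0})$ pieces contained in $b$-cells.

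The $b$-pieces of measure at most $e^{-F_3}$ have total measure $O(e^{-F_0-\tau})=o(\alpha(Y))$. By \eqref{light}, each $y$ in any other $b$-piece has a partner $y'$ in the same piece with $y'-y\notin U(a\vee b-h)$. Fixing the $a$-pieces of $y$ and of $y'$ leaves a set $\cF_2$ with
$$\alpha(\cF_2)\ge n^{-O(1)}e^{F_0-2F_1}>e^{\tau/2-F_3}.$$
Put $\theta=x'-x$ for one $x\in\cF_2$. For $y\in\cF_2$, the point $y'-y-\theta$ lies in both $U(a-\iota)$ and $U(b-\iota)$. By \eqref{hull},
\begin{equation}\label{partner}
y'-y-\theta\in U(a\vee b-\iota).
\end{equation}
Moreover $\theta$ has a lift with $c(\tilde\theta)\ge b$ and $c_i(\tilde\theta)<a_i-h$ for some $i$.

\emph{Step 2: a common facet for the differences.} Pass from $a$ to a window $\ge a\vee b-h$ in $M=O(1)$ moves. Each move adds $\ell$ to a coordinate $i'$ whose current value $g$ is less than $b_{i'}-h$. Lift $\cF_2$ to a translate of $B(a+\iota)$. At each move, take a maximal subset of the current set whose differences $\tilde z$ have $c_{i'}(\tilde z)<g+\ell+\iota$. If it has at least $e^{\tau/2M}$ elements, stop. Otherwise keep a proportion at least $e^{-\tau/2M}$ of the current set that lies in one translate of $B(c+\iota)$, where $c$ is the new window.

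By \eqref{light}, we must stop. We obtain $\cF_3\subset\cF_2$ with $\log\#\cF_3\gg\tau$, an index $i'$, and $g\in[a_{i'},b_{i'}-h)$. Each difference of distinct points of $\cF_3$ has a lift with $c(\tilde z)\ge a$ and $g\le c_{i'}(\tilde z)\le g+2\ell$. Since $a_i>b_i$ and $a_{i'}<b_{i'}$, we have $i\ne i'$. We call these lifts, and the lifts $\tilde\theta,\dots,q\tilde\theta$, \emph{principal}.

\emph{Step 3: candidate positions.} Define $p^*\in\mathfrak a$ by
$$p^*_i=c_i(\tilde\theta)+5D\ell,\qquad p^*_{i'}=g+5D\ell,\qquad p^*_l=(a\wedge b)_l-w\quad(l\ne i,i').$$
The condition $|p^*|=0$ determines $w$, and gives $2^j/D\le w\le O_d(2^j)$. Choose three further indices $l_1,l_2,l_3$. The \emph{candidates} are the $A^2$ points
$$p^*+10D^2\ell\,\big(u(\mathbf e_{l_1}-\mathbf e_{l_3})+u'(\mathbf e_{l_2}-\mathbf e_{l_3})\big),\qquad u,u'\in\{0,\dots,A-1\}.$$
For large $r$, each candidate satisfies $p\le a\vee b-h/2$. Also, for a principal lift $\tilde z$, the vector $p-c(\tilde z)$ has one coordinate ($i$ or $i'$) in $[4D\ell,6D\ell]$, and all its other coordinates are at most $0$.

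Let $z$ have a principal lift $\tilde z$. Say that $z$ is \emph{attached} to a candidate $p$ if it has a lift $\tilde z'$ with $|c(\tilde z')|\ge\kappa'\ell/2$ and $c(\tilde z')\ge p-2D\ell$. Necessarily $\tilde z'\ne\tilde z$. One lift cannot serve two candidates $p,p'$, since then
$$|c(\tilde z')\wedge c(\tilde z)|\ge|p\vee p'|-6D^2\ell\ge4D^2\ell,$$
contrary to \eqref{disj}. The simplices of these lifts meet a cube of side $O_d(A\ell)$. By Corollary \ref{sparse}(i), $z$ is attached to at most $O_d(A/\kappa')+o(1)\le A^2/(3q)$ candidates. If $z$ is not attached to $p$, it is $\kappa'$-free on $Q_{j-r}(p)$.

\emph{Step 4: choice of the cube.} At least $2A^2/3$ candidates have none of $\theta,\dots,q\theta$ attached. Go through them in turn, starting with the set $\cF_3$. At a candidate $p$, take a maximal subset of the current set whose differences are $\kappa'$-free on $Q_{j-r}(p)$. If it has at least $(\#\cF_3)^{1/(2A^2)}$ elements, call it $\cF'$ and put $Q'=Q_{j-r}(p)$.

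Otherwise the current set is covered by sets $y+U(c)$, with $y$ in the subset. Here $c$ ranges over $n^{O(1)}$ integer windows with $|c|\ge\kappa'\ell-D$ and $c\ge p-D\ell-1$. Keep the largest part. All its differences lie in $U(c-\iota)$, so they are attached to $p$.

If we never stopped, at least two points would remain at the end, with a difference attached to $2A^2/3$ candidates. This is impossible. So (i) holds, and (ii) follows from \eqref{partner} because $p\le a\vee b-h/4$ on $Q'$.
\end{proof}

\subsection{The inductive step}

Fix a real continuous function $\phi$ on $X$ with $|\phi|\le1$.

\begin{definition}
The statement $\mathrm P(N,\beta,\delta)$ is the following. For all $\kappa>0$ and $q\in\mathbb N$ there are a dyadic cube $Q_0$ of arbitrarily large side $n$, points $\theta_1,\dots,\theta_N\in X$, and $\cF\subset X$ with $\#\cF=\lceil\exp(n^\delta)\rceil$, such that:

(1). the points $m\theta_l$ with $1\le m\le q$, and all differences of distinct points of $\cF$, are $\kappa$-free on $Q_0$;

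(2). for each $x\in\cF$, the mean over $p\in Q_0$ of
$$\Phi_x(p)=2^{-N}\sum_{\varepsilon\in\{0,1\}^N}\phi\Big(u_p\big(x+\textstyle\sum_l\varepsilon_l\theta_l\big)\Big)$$
is at least $\beta$.
\end{definition}

\begin{proposition}\label{step}
If $0<\beta'<\beta$ and $30t_0\le\delta'<\delta<1$, then $\mathrm P(N,\beta,\delta)$ implies $\mathrm P(N+1,\beta',\delta')$.
\end{proposition}

\begin{proof}
Let $\kappa'$ and $q$ be given, and take $r$ from Lemma \ref{fork}. Put $\eta=(\beta-\beta')/3$ and $\gamma=(\delta-\delta')/8$. Apply $\mathrm P(N,\beta,\delta)$ with the same $q$, with $\kappa$ small, and then with $n=2^J$ large. Fix a typical $x\in\cF$, and regard $p$ as uniformly random in $Q_0$.

\emph{Information grows on some block of scales.} Put $J'=\lfloor\gamma J\rfloor$ and $\Lambda=10t_0J'$, and let
$$j^{(l)}=\lceil J+\log_2\kappa\rceil-lJ',\qquad\lambda^{(l)}=\log\log\#\cF-l\Lambda .$$
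Since $\Lambda\le\frac\delta2J'\log2$, we have $\lambda^{(l)}\ge\frac\delta2(J+j^{(l)})\log2$. By (1), $\log f_x(Q_{j^{(0)}}(p))=\lambda^{(0)}$. By Lemma \ref{typ}, $\log f_x(Q_j(p))\le j\log2+O(\log J)$. So there is a least $l\ge1$ with $\log f_x(Q_{j^{(l)}}(p))\le\lambda^{(l)}$, and it has $j^{(l)}\ge\delta J/4$.

Thus $p$ satisfies the two inequalities of Proposition \ref{slow} for $\cJ=[j^{(l)},j^{(l-1)})$ and $\lambda_0=\lambda^{(l)}$. For $j\in\cJ$,
\begin{equation}\label{level}
e^{\lambda_0}\ge2^{\delta(j-\gamma J)}\ge2^{(\delta-4\gamma)j}.
\end{equation}
There are $O(1/\gamma)$ blocks. So with probability at least $1-\eta/3$, the block of $p$ contains at least $t_0^2J'$ scales $j$ with a fork near $Q_{j+m_1}(p)$.

\emph{The bias survives at most scales.} Let $M_j(p)$ be the mean of $\Phi_x$ on $Q_j(p)$. Let $G$ be the event that $M_j(p)\ge\beta-\eta$ for all $0\le j\le J$. Stopping at the largest cube where this fails shows that $\mathbb P(G)\ge\eta$.

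Call $j$ \emph{good} for $p$ if, on every cube of $\cQ_{j-r}$ within distance $C_d2^j$ of $Q_{j+m_1}(p)$, the mean of $\Phi_x$ is at least $\beta-2\eta$ and all the $m\theta_l$ are $\kappa'$-free. Take a large constant $r'$. If $p\in G$ and $j\in[\delta J/4,J-r']$ is not good, then one of the following occurs.
\begin{itemize}
\item One of these cubes is not inside $Q_{j+r'}(p)$. This has probability $O(2^{-r'})$.
\item $M_{j-r}$ differs from $M_{j+r'}$ by more than $\eta$ somewhere on $Q_{j+r'}(p)$. By orthogonality of martingale differences, these probabilities have sum $O_{r,r',\eta}(1)$ over $j$.
\item $p$ is within $O(2^j)$ of a simplex of some $m\theta_l$ that meets $Q_0$ and has size at least $\kappa'2^{j-r}$. This size is less than $\kappa n$ by (1). So by Corollary \ref{sparse}(i) the probability is $O(\kappa)+o(1)$, with a constant independent of $\kappa$.
\end{itemize}
Choose $r'$ large and $\kappa$ small. By Markov's inequality, all $p\in G$ outside a set of probability $\eta/3$ have fewer than $t_0^2J'$ scales in $[\delta J/4,J]$ that are not good.

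\emph{Conclusion.} Every typical $x$ therefore has a point $p$ and a good scale $j$ with a fork near $V=Q_{j+m_1}(p)$. The block, $j$, $V$ and the fork can be chosen in $n^{O(1)}$ ways. So they are common to a set $\cF_1$ of measure at least $n^{-O(1)}$. Apply Lemma \ref{fork}, and put $\theta_{N+1}=\theta$.

By \eqref{level}, $\cF'$ has more than $\exp(2^{\delta'j})$ elements, and we discard any surplus. Property (1) holds on $Q'$, by the lemma and by goodness. For $y\in\cF'$, the new function is $\frac12(\Phi_y+\Phi_{y+\theta})=\frac12(\Phi_y+\Phi_{y'})+o(1)$ on $Q'$. Its mean is at least $\beta-2\eta-o(1)\ge\beta'$.
\end{proof}

\section{Measure-theoretical results}\label{meas}

\subsection{Large cubes carry no bias}

\begin{lemma}\label{nonconc}
For each nontrivial character $\xi$ of $X$ and each $\eta>0$ there is $q\in\mathbb N$ with the following property. If $\theta,\dots,q\theta$ are $\frac1q$-free on a dyadic cube $Q$ of side at least $q$, then $|\xi(u_p\theta)-1|\le\frac1q$ for at most a proportion $\eta$ of $p\in Q$.
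\end{lemma}

\begin{proof}
Otherwise take counterexamples with $q\to\infty$, and let $\nu$ be a weak limit of the distributions of $u_p\theta$. It is $\Gamma$-invariant, and $\nu(\ker\xi)\ge\eta$.

Fix $m\ge1$. If $mu_p\theta$ lies in a sufficiently small neighbourhood of $0$, then $p$ lies in a simplex of $m\theta$ of size at least any prescribed $2^I$. By freeness and Corollary \ref{sparse}(i), the proportion of such $p$ is $O(\sum_{i\ge I}\rho_i+1/q)$. Hence $\nu$ gives no mass to torsion points.

Identify the dual of $X$ with a fractional ideal of $\cO$. Let $W(x)\subset K$ be the $\mathbb Q$-span of the characters that are trivial at $x$. The map $W$ is equivariant and takes countably many values. So $W(x)$ almost surely has a finite $\Gamma$-orbit, and Condition \ref{cond}(2) forces $W(x)=0$ or $K$. Thus, for some character $\xi_0\ne0$, the set $C$ of points annihilated by $\cO_K\xi_0$ has positive measure. Here $\cO_K$ is the ring of integers.

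For each finite $v\in S$ choose $u\in\Gamma$ with $\|u\|_v>1$. By Poincar\'e recurrence, almost every $x\in C$ is annihilated by $u^l\cO_K\xi_0$ for infinitely many $l\ge0$. These modules, together with $\cO_K\xi_0$, generate $\cO\xi_0$, which has finite index in the dual. So almost every $x\in C$ is torsion, a contradiction.
\end{proof}

\begin{corollary}\label{nobias}
Let $\phi$ be a trigonometric polynomial with $\int\phi\,d\mX=0$. Then $\mathrm P(0,\beta,\delta)$ is false for all $\beta>0$ and $30t_0<\delta<1$.
\end{corollary}

\begin{proof}
Otherwise Proposition \ref{step} gives $\mathrm P(N,\beta/2,30t_0)$ for every $N\ge1$. We have
$$|\Phi_x(p)|\le\sum_\xi|\hat\phi(\xi)|\prod_{l=1}^N\frac{|1+\xi(u_p\theta_l)|}2 .$$
Given $\eta$, take $q$ as in Lemma \ref{nonconc} for all the characters occurring in $\phi$, and take $\kappa=1/q$. For each $\xi$, outside a proportion $2\eta$ of $Q_0$, at least half of the factors are at most $(1-\frac1{4q^2})^{1/2}$. Hence
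$$\beta/2\le\Big(2\eta+\big(1-\tfrac1{4q^2}\big)^{N/4}\Big)\sum_\xi|\hat\phi(\xi)| .$$
Let $N\to\infty$ and then $\eta\to0$.
\end{proof}

\subsection{Proof of the main theorems}

\begin{proof}[Proof of Theorem \ref{main}]
By approximation and scaling, assume that $\varphi$ is a trigonometric polynomial with $0\le\varphi\le1$. Put $\phi=\int\varphi\,d\mX-\varphi$. Suppose that the theorem fails for a sequence of pairs $(r,\mu)$ with $r\to0$, and put $\beta=\epsilon/4$. We verify $\mathrm P(0,\beta,\delta_d/4)$. Since $\delta_d/4\ge50t_0$, this contradicts Corollary \ref{nobias}.

Let $\mathcal L$ be the set whose measure appears in the theorem. Fix $0<\kappa<1$. Choose $r_1$ such that every simplex of size $\kappa2^j/4$ contains a cube of $\cQ_{j-r_1}$, and let $r_2$ be a large constant. Take $x$ with law $\mu$, and independently $p$ uniform in a very large dyadic cube. Let $M_j$ and $N_j$ be the means of $\phi(u_{p'}x)$ and $\mathbf 1_{\mathcal L}(u_{p'}x)$ over $p'\in Q_j(p)$. By orthogonality of martingale differences, there is $j$ with
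$$(\log\tfrac1r)^2\le n:=2^j\le(\log\tfrac1r)^3,\qquad\|N_{j-r_1}-N_{j+r_2}\|_2=o(1).$$

By invariance, $\mathbb P(N_{j+r_2}\ge\beta)\ge\mu(\mathcal L)-\beta$. Since $\varphi\ge0$, we also have $\int\varphi\,d\mu\ge\mathbb P(M_j<\beta)\int\varphi\,d\mX-\beta$. As the theorem fails, it follows that
$$\mathbb P(N_{j+r_2}\ge\beta,\ M_j\ge\beta)\ge\beta .$$
On this event, apart from probability $O(2^{-r_2})+o(1)$, every cube of $\cQ_{j-r_1}$ within distance $3n$ of $Q_j(p)$ contains a point $p'$ with $u_{p'}x\in\mathcal L$. So there are $Q_0\in\cQ_j$ and a set $X_0$ with $\mu(X_0)\ge\beta/2$ on which this property holds for $Q_0$ and $M_j\ge\beta$.

Let $x\in X_0$, and suppose that $y-x$ is not $\kappa$-free on $Q_0$. Then $y\in x+U(c)$ for one of $n^{O(1)}$ integer windows $c$, with $\kappa n/2\le|c|\le\kappa n$ and with $T(c)$ within distance $3n$ of $Q_0$. The simplex $T(c-\frac{\kappa n}{4D})$ contains a point $p'$ as above, and $u_{p'}(x+U(c))\subset B(u_{p'}x,r)$. By invariance, all such $y$ form a set of measure at most $n^{O(1)}\exp(-n^{\delta_d/3})$.

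Now choose $\lceil\exp(n^{\delta_d/4})\rceil$ independent points of $X_0$ according to the normalized restriction of $\mu$. With positive probability all their differences are $\kappa$-free on $Q_0$. They form the required family.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ergodic}]
If $\mu(\mathcal L)\ge\epsilon$ along a sequence $r\to0$, then Theorem \ref{main} gives $\mu\ge\epsilon\mX$. Ergodicity then gives $\mu=\mX$. So $\mu(\mathcal L)\to0$. A maximal family of disjoint $r$-balls centred outside $\mathcal L$ has at most $\exp((\log\frac1r)^{\delta_d})$ members, and the doubled balls cover $X\setminus\mathcal L$.

For the circle, the factor map $X\to\mathbb T$ sends small $r$-balls into $r$-balls. So Theorem \ref{main}, applied to lifted measures, holds on $\mathbb T$ as well, and the same argument applies.
\end{proof}

\section{Appendix: Number-theoretical applications}\label{app}

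\begin{corollary}\label{finite}
Consider a Cartan action of rank $d\ge d_0$, or $d\ge d_0$ pairwise coprime multipliers on $\mathbb T$, and let $\delta>\delta_d$. Let $E_i$ be finite invariant sets that are $r_i$-separated, where $r_i\to0$ and $\#E_i\ge\exp((\log\frac1{r_i})^\delta)$. Then the uniform measures on $E_i$ converge to Haar measure.
\end{corollary}

\begin{proof}
Apply Theorem \ref{main} with $r=r_i/3$. For large $i$ the set $\mathcal L$ has full measure. So every limit is a probability measure that dominates Haar measure.
\end{proof}

\begin{proof}[Proof of Theorem \ref{sums}]
The set $\{bh/N:h\in H\}\subset\mathbb T$ is invariant and $\frac1N$-separated, and has $|H|$ elements. Apply Corollary \ref{finite} to an arbitrary sequence of triples $(N,H,b)$ with $N\to\infty$.
\end{proof}

The appendix of \cite{W} uses density of unit orbits to find elements of small norm in residue classes. In that setting we obtain equidistribution.

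\begin{corollary}
Let $K$ be a non-CM field of unit rank $d\ge d_0$, let $I_0$ be a nonzero ideal, and let $\delta>\delta_d$. Let $I=\lambda I_0$ run through integral ideals with $N(I)\to\infty$. Let $E_I\subset\cO_K/I$ be invariant under the units, with $\#E_I\ge\exp((\log N(I))^\delta)$. Then $\lambda^{-1}E_I$ equidistributes in $(K\otimes\mathbb R)/I_0$.
\end{corollary}

\begin{proof}
A nonzero element of $\lambda^{-1}\cO_K$ has norm $\gg N(I)^{-1}$ in absolute value. So the points of $\lambda^{-1}E_I$ are at mutual distance $\gg N(I)^{-1/[K:\mathbb Q]}$. Apply Corollary \ref{finite} with an exponent between $\delta_d$ and $\delta$.
\end{proof}

\end{document}
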